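\documentclass{amsart}
\usepackage{amssymb}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\newcommand{\C}{\mathbb C}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\kk}{\Bbbk}
\newcommand{\cA}{\mathcal A}
\newcommand{\cR}{\mathcal R}
\newcommand{\cO}{\mathcal O}
\newcommand{\fo}{\mathfrak o}
\newcommand{\fp}{\mathfrak p}
\newcommand{\ep}{\varepsilon}
\newcommand{\br}[1]{\langle #1\rangle}
\newcommand{\trdeg}{\operatorname{tr.deg}}
\newcommand{\lc}{\operatorname{lc}}

\title[Higher order Painlev\'e equations]{Irreducibility and B\"acklund transformations of the higher order Painlev\'e equations of type $A^{(1)}_l$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

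\begin{abstract}
The general solution of the Noumi--Yamada system of type $A^{(1)}_l$ is shown to be irreducible for every $l\ge2$ and all normalized parameters. For generic parameters the system is strongly minimal, and all algebraic relations among its solutions come from the extended affine Weyl group.
\end{abstract}

\maketitle

\section*{Introduction}

In this paper we determine the algebraic relations among the solutions of the systems of type $A^{(1)}_l$ $(l\ge2)$ introduced by Noumi and Yamada \cite{NY}. The main theorem of \cite{NY} states that the extended affine Weyl group $\widetilde W$ acts on these systems by B\"acklund transformations. We prove a strong converse: for generic parameters, this action accounts for every algebraic relation among solutions.

\medskip
The unknowns $f_0,\dots,f_l$ and the parameters $\alpha_0,\dots,\alpha_l$ are indexed modulo $l+1$, and $k=\alpha_0+\dots+\alpha_l$. For $l=2n$ the system is
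\begin{equation}\label{even}
\frac{df_j}{dt}=f_j\sum_{r=1}^n(f_{j+2r-1}-f_{j+2r})+\alpha_j,
\end{equation}
and for $l=2n+1$ it is
\begin{equation}\label{odd}
\begin{split}
\frac{df_j}{dt}={}&f_j\sum_{1\le r\le s\le n}(f_{j+2r-1}f_{j+2s}-f_{j+2r}f_{j+2s+1})\\
&+\Big(\frac k2-\sum_{r=1}^n\alpha_{j+2r}\Big)f_j+\alpha_j\sum_{r=1}^nf_{j+2r}.
\end{split}
\end{equation}
After normalization both have order $2n$. We show that the general solution is irreducible whenever $k\ne0$. For generic parameters we show that there are no special solutions at all, and that solutions are algebraically independent unless two of them are related by $\widetilde W$.

For $l=2,3$, that is for $P_{\rm IV}$ and $P_{\rm V}$, irreducibility is known from \cite{NO,UW,W}. The independence of the solutions of one generic equation of these two families is due to Nagloo and Pillay \cite{NP1,NP2}. Eagles and Nagloo \cite{EN} recently classified the relations between all equations of the family $P_{\rm II}$. For $l\ge4$, rational solutions have been classified for $l$ even \cite{GGM} and for $l=5$ \cite{Ma}. We know of no earlier irreducibility theorem in this range, and of no proof that $\widetilde W$ exhausts the B\"acklund transformations.

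\medskip
The results are stated in Section 1. Sections 2 and 3 prepare the Lax matrix and its autonomous limit. In Section 4 we exclude invariant subvarieties, using algebraic versions of Whitham averaging (cf.\ \cite{FFM}) and of Melnikov's argument. Section 5 proves irreducibility. In Section 6 we classify the relations. That section follows the plan developed for $P_{\rm I}$ and $P_{\rm II}$ in \cite{Ni,Na,EN}: show that a relation is birational, put it in a normal form, and test it on the formal solutions at infinity.

\section{Affine Weyl group and algebraic relations}

The generators of $\widetilde W=\br{s_0,\dots,s_l,\pi}$ act by
\begin{gather*}
s_i(\alpha_i)=-\alpha_i,\quad s_i(\alpha_{i\pm1})=\alpha_{i\pm1}+\alpha_i,\quad s_i(f_{i\pm1})=f_{i\pm1}\pm\frac{\alpha_i}{f_i},\\
\pi(\alpha_j)=\alpha_{j+1},\quad\pi(f_j)=f_{j+1},
\end{gather*}
the other variables being fixed by $s_i$. Write
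\[
N=l+1=2n+1+e,\qquad e\in\{0,1\}.
\]
For $e=1$ put $g_0=\sum f_{2r}$ and $g_1=\sum f_{2r+1}$, so that $dg_i/dt=kg_i/2$. The system \eqref{odd} is invariant under the \emph{gauge transformations} $f_j\mapsto c^{(-1)^j}f_j$ with $c$ constant. We use them to impose $g_0=g_1$.

In both cases we take $x=(f_0+\dots+f_l)/k$ as independent variable and write $'=d/dx$. The system then becomes the periodic dressing chain of \cite{VS,A}:
\begin{equation}\label{chain}
f_j=w_j+w_{j+1},\qquad f_j'=w_{j+1}^2-w_j^2+\alpha_j,\qquad\sum_jw_j=\frac{kx}2.
\end{equation}
The $w_j$ are polynomials in $f$ and $1/x$ (see the Appendix), and the phase space is an affine space of dimension $2n$ over $\C(x)$. Unless $k$ is displayed, we scale it to $1$.

We call $\alpha$ \emph{generic} if $\alpha_1,\dots,\alpha_l$ are algebraically independent over $\Q$. Solutions are taken in arbitrary differential fields containing $\C(x)$. A solution $f$ is \emph{general over $F$} if $\trdeg_FF(f)=2n$.

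\begin{thm}\label{T1}
Let $\alpha$ be arbitrary, and let $f$ be a solution that is general over $\C(x)$. Over any differential field $F\supset\C(x)$, the solution $f$ is either algebraic or general.
\end{thm}

\noindent In particular $f$ cannot be reached by solving finitely many equations of order less than $2n$.

\begin{thm}\label{T2}
If $\alpha$ is generic, every solution is general over $\C(x)$.
\end{thm}

\noindent Together, these theorems say that the system with generic parameters is strongly minimal.

\begin{thm}\label{T3}
For $i=1,\dots,m$, let $f^{(i)}$ be a solution of the system of type $A^{(1)}_{l_i}$ with generic parameter $\alpha^{(i)}$. Then
\[
\trdeg_{\C(x)}\C(x)(f^{(1)},\dots,f^{(m)})=2\sum_i\lfloor l_i/2\rfloor,
\]
unless for some $i\ne j$ one has $l_i=l_j$ and $(\alpha^{(j)},f^{(j)})=\omega(\alpha^{(i)},f^{(i)})$ with $\omega\in\widetilde W$.
\end{thm}

\noindent No independence is assumed between the different $\alpha^{(i)}$.

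As in \cite{NY}, a B\"acklund transformation is a $\C$-automorphism of the rational function field $\C(\alpha;f)$ that commutes with $d/dt$. Here no normalization is imposed. We say that it \emph{preserves time} if it fixes $\sum f_j$ for $l$ even, or $g_0g_1$ for $l$ odd.

\begin{cor}
For $l$ even, the B\"acklund transformations preserving time are exactly the elements of $\widetilde W$. For $l$ odd, they are the elements of $\widetilde W$ up to a gauge transformation.
\end{cor}

\begin{proof}
Such a transformation $\varphi$ fixes $k$. The algebraic closure of the field of constants of $\C(\alpha;f)$ is abstractly isomorphic to $\C$. After scaling and gauging, $f$ and $\varphi(f)$ are dependent solutions with generic parameters and the same $x$. Apply Theorem \ref{T3}.
\end{proof}

\begin{rem}
Theorem \ref{T2} needs a hypothesis on $\alpha$. For example, $f_j=0$ is invariant when $\alpha_j=0$, and $f_j=x/N$ is a solution when all $\alpha_j=1/N$. We do not classify the special solutions, or the relations, for nongeneric parameters.
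\end{rem}

\section{Lax matrix}

Choose constants $\ep_j$ with $\alpha_j=\ep_j-\ep_{j+1}$, so that $\ep_{j+N}=\ep_j-k$. Put $u_j=w_j^2-w_j'-\ep_j$. Then \eqref{chain} gives $u_{j+1}=u_j+2w_j'$. The reflection $s_j$ exchanges $\ep_j$ and $\ep_{j+1}$, and acts by
\begin{equation}\label{sw}
w_j\mapsto w_j-\frac{\alpha_j}{f_j},\qquad w_{j+1}\mapsto w_{j+1}+\frac{\alpha_j}{f_j}.
\end{equation}
Among the potentials it changes only $u_{j+1}$. Modulo a common shift, $\widetilde W$ acts on $(\ep_0,\dots,\ep_l)$ as the group generated by permutations and by translations by $k\Z^N$.

Set
\[
U_u=\begin{pmatrix}0&1\\ \lambda+u&0\end{pmatrix},\quad
\Lambda(w,\zeta)=\begin{pmatrix}w&1\\ w^2+\lambda-\zeta&w\end{pmatrix},\quad
E_{21}=\begin{pmatrix}0&0\\1&0\end{pmatrix},
\]
and $M=\Lambda(w_l,\ep_l)\cdots\Lambda(w_0,\ep_0)$. Then
\[
M'=U_{u_0+k}M-MU_{u_0},\qquad\det M=P:=\prod_{j=0}^l(\ep_j-\lambda).
\]
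The kernel of $M(\ep_0)$ contains ${}^t(1,-w_0)$. Hence, if the roots of $P$ are simple, the $w_j$ are recovered rationally from $M$ and $\ep$, one after another.

Put $\kappa=(\sum w_j)^e$ and $\hbar=k/\kappa$, and write $M=\frac12T+\kappa X$ with $T=\operatorname{tr}M$. Expanding the product gives
\begin{equation}\label{shape}
X=\begin{pmatrix}B&A\\ C&-B\end{pmatrix},\qquad
\begin{aligned}
A&=\lambda^n+A_1\lambda^{n-1}+\dots+A_n,\\
B&=-\tfrac e4\hbar\lambda^n+B_1\lambda^{n-1}+\dots+B_n,\\
C&=\lambda^{n+1}+C_1\lambda^n+\dots+C_{n+1},\\
T&=2e\lambda^{n+1}+T_0\lambda^n+\dots+T_n.
\end{aligned}
\end{equation}
With $v=u_0+k/2=C_1-A_1$, the equations become
\begin{equation}\label{lax}
X'=[U_v,X]+\frac\hbar2(TE_{21}-eX),\quad T'=\hbar\kappa^2A,\quad
\kappa'=\frac e2\hbar\kappa,\quad\hbar'=-\frac e2\hbar^2.
\end{equation}
The polynomial $\Delta=B^2+AC$ is monic of degree $2n+1$ and satisfies
\begin{equation}\label{delta}
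\Delta'=\hbar\big(\tfrac12TA-e\Delta\big),\qquad P=\tfrac14T^2-\kappa^2\Delta.
\end{equation}

Let $\cR$ be the polynomial ring over $\C$ in the $A_j,B_j,C_j,T_j$, in $\hbar$, and, if $e=1$, in $\kappa$. It has dimension $N+2n+2$. We give $A_j,C_j$ weight $2j$, $B_j$ weight $2j+1$, $T_j$ weight $2j+1+e$, $\hbar$ weight $2-e$, and $\kappa$ weight $e$. Then \eqref{lax} defines a derivation of $\cR$ of weight $1$. It kills $k=\hbar\kappa$ and the coefficients of $P$.

\section{Stationary flows}

Let $L$ be a differential field and $\kk\supset\C$ an algebraically closed field of constants of $L$. A \emph{stationary matrix} is a matrix $X$ over $L[\lambda]$ of the shape \eqref{shape} with $\hbar=0$ and $n\ge0$, such that $X'=[U_v,X]$ and $\Delta\in\kk[\lambda]$.

Let $\zeta$ be a multiple root of $\Delta$. If $X(\zeta)=0$, put $X^\flat=X/(\lambda-\zeta)$. Otherwise $A(\zeta)\neq0$, and $w=B(\zeta)/A(\zeta)$ satisfies $w^2-w'=v+\zeta$. The conjugate $\Lambda X\Lambda^{-1}$ by $\Lambda=\Lambda(w,\zeta)$ is then a stationary matrix with potential $v^\flat=v+2w'$. Its upper right entry $\hat A$ satisfies
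\begin{equation}\label{darboux}
(\lambda-\zeta)A\hat A=\Delta-(B-wA)^2,\qquad\hat A=A+\Big(\frac{B-wA}{\lambda-\zeta}\Big)'.
\end{equation}
Thus $\hat A(\zeta)=0$, so the whole matrix vanishes at $\zeta$. We put $X^\flat=\Lambda X\Lambda^{-1}/(\lambda-\zeta)$.

Write $\Delta=S^2Q$ with $Q$ monic and squarefree of degree $2\gamma+1$. Repeating the construction, we reach a stationary matrix $\tilde X$ with $\det\tilde X=-Q$. The field $\kk(X)$ is obtained from $L_0=\kk(\tilde X)$ by successively adjoining solutions of Riccati equations $w'+w^2=v^\flat+\zeta$.

We use the following classical facts (\cite[Ch.~IIIa]{Mu}, \cite{BEL}). The matrices of the shape of $\tilde X$ with determinant $-Q$ are the points of $J\setminus\Theta$, where $J$ is the Jacobian of $y^2=Q$ and $\Theta=\{\theta=0\}$ is its theta divisor. The derivation is a constant vector field $\partial$. It pairs to zero with a holomorphic form $q\,d\lambda/y$ exactly when $\deg q\le\gamma-2$. The coefficients of $\tilde A$, including the leading one, span the same space as $1$ and the functions $\partial\partial_\eta\log\theta$ $(\eta\in\operatorname{Lie}J)$.

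Let $J_0$ be the smallest abelian subvariety of $J$ tangent to $\partial$, and put $a=\dim J_0$. Note that $a\ge1$ if $\gamma\ge1$. The first lemma is an infinitesimal argument of the kind used in \cite{Pi}.

\begin{lem}\label{codim}
If $a<\gamma$, the coefficients of $Q$ have transcendence degree at most $\gamma+1$ over $\C$.
\end{lem}

\begin{proof}
Let $H\subset H^1_{\rm dR}(J)$ be the cohomology of $J/J_0$. Its holomorphic forms $q_1\,d\lambda/y$ give a space $H_1$ of polynomials of dimension $\gamma-a$, with $\deg q_1\le\gamma-2$. The forms $q_2\,d\lambda/y$ with $\deg q_2\le\gamma$ are orthogonal to these for the cup product. So those orthogonal to all of $H$ give a space $H_2$ of dimension at least $a+1$.

For any $\C$-derivation $\delta$ of $\kk$, the Gauss--Manin connection $\nabla_\delta$ preserves $H$. Pair $\nabla_\delta(q_1\,d\lambda/y)$ with $q_2\,d\lambda/y$. There is no residue at infinity, and the residues at the finite branch points give
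\[
\sum_{Q(r)=0}\frac{q_1(r)q_2(r)}{Q_\lambda(r)^2}\,(\delta Q)(r)=0\qquad(q_i\in H_i).
\]
The products $q_1q_2$ have degree less than $\deg Q$. They span a space of dimension at least $\dim H_1+\dim H_2-1\ge\gamma$. Hence $\delta Q$ satisfies $\gamma$ independent linear conditions.
\end{proof}

The next lemma holds on any principally polarized abelian variety with a constant vector field $\partial$.

\begin{lem}\label{theta}
Let $c\in\kk$ and $\eta\in\operatorname{Lie}J_0$. If, on a coset of $J_0$ not contained in $\Theta$, the function $c+\partial\partial_\eta\log\theta$ equals $\partial G$ with $G$ algebraic, then $c=0$ and $\eta=0$.
\end{lem}

\begin{proof}
We may assume that $\kk=\C$ and, after taking a trace, that $G$ is rational. On the universal cover of the coset, the partial derivatives of $\partial_\eta\log\theta-G$ are periodic and killed by $\partial$. They are therefore constant, and the quasi-periods of $\partial_\eta\log\theta$ along $J_0$ are $\C$-linear. Their antilinear part is the pairing with $\eta$ under the polarization, which is definite. So $\eta=0$. Then $G$ is affine linear and periodic, so $c=0$.
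\end{proof}

Call a discrete valuation of $L$, trivial on $\kk$, \emph{small} if $|c'|\le|c|$ for all $c$. Call $c$ \emph{bounded} if $|c|\le1$ for every small valuation. Bounded elements form an integrally closed ring.

The coefficients of $X$ are bounded. Otherwise, rescale them according to their weights so that the largest has absolute value $1$. The reduction then satisfies $[U_v,X]=0$ and $\Delta=(\lambda+v)A^2=\lambda^{2n+1}$. So all the reduced coefficients vanish, which is absurd. The Riccati solutions $w$ above are then bounded as well.

\begin{lem}\label{bounded}
Let $L$ be finite over $\kk(X)$.

$(1)$ Every bounded constant of $L$ lies in $\kk$.

$(2)$ The coefficients of $A$ span a space of dimension at least $a+1$ modulo derivatives of bounded elements.
\end{lem}

\begin{proof}
A small valuation on a differential field between $L_0$ and $L$ extends to a small valuation of $L$. Indeed, in an algebraic step every extension is small, and in a transcendental Riccati step the Gauss extension is small. It follows that a bounded $G$ with $G'\in L_0$ is algebraic over $L_0$, since otherwise the degree in $G$ would be a small valuation of $L_0(G)$.

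(1) Let $G\notin\kk$ be a bounded constant. Some coefficient $c$ of its minimal polynomial over $L_0$ is a constant outside $\kk$. The locus of $\tilde X$ in $J$ is $J_0$-stable, and $c$ is a $J_0$-invariant function on it. A polar divisor of $c$ on the normalization of this projective variety gives a small valuation with $|c|>1$. Some extension of it has $|G|>1$, a contradiction.

(2) By \eqref{darboux}, the coefficients of $A-S\tilde A$ are derivatives of bounded elements. So we may replace $A$ by $S\tilde A$, or by $\tilde A$. A bounded primitive of an element of $L_0$ is algebraic over $L_0$. Now apply Lemma \ref{theta} on a general coset in the locus of $\tilde X$.
\end{proof}

\begin{lem}\label{node}
Assume that the coefficients of $S$ and $Q$ are algebraically independent over $\C$. Let $\zeta$ be a root of $S$, and let $\chi_0^2=\Delta^\flat(\zeta)\ne0$.

$(1)$ No nonzero nilpotent matrix $Y$, algebraic over $\kk(X^\flat)$, satisfies $Y'=[U_{v^\flat}(\zeta),Y]$.

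$(2)$ Suppose $X(\zeta)\ne0$, and put $\chi=B_\lambda(\zeta)-wA_\lambda(\zeta)$. Then
\[
\chi'=-A(\zeta),\qquad[X_\lambda(\zeta),X(\zeta)]=2\chi X(\zeta).
\]
For each sign there is a small valuation of $\kk(X)$ at which $X(\zeta)$ has residue $0$ and $\chi$ has residue $\pm\chi_0$.
\end{lem}

\begin{proof}
We prove at the same time, by induction on $\deg S$, that the constants of $\C(X)$ are algebraic over $\C(\Delta)$. For $S=1$ this holds because $J_0=J$ by Lemma \ref{codim}.

By induction, the constant $\zeta$ is transcendental over $\C(X^\flat)$. The degree in $\zeta$ therefore extends to a valuation of the algebraic closure of $\kk(X^\flat)$ that is trivial on $\C(X^\flat)$ and is not raised by the derivation. In this field every logarithmic derivative has degree at most $0$.

In (1), the element $w=-Y_{12}'/2Y_{12}$ would satisfy $w^2-w'=v^\flat+\zeta$. It would have degree $1/2$, which is impossible.

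In (2), the first identity is \eqref{darboux} at $\lambda=\zeta$. The second holds because $\Delta_\lambda(\zeta)=0$, so that the kernel of $X(\zeta)$ is an eigenline of $X_\lambda(\zeta)$. The Riccati equation $w'+w^2=v^\flat+\zeta$ has the particular solutions $w_\pm=(-B^\flat(\zeta)\pm\chi_0)/A^\flat(\zeta)$. From $X=(\lambda-\zeta)\Lambda^{-1}X^\flat\Lambda$ one finds
\[
A(\zeta)=-A^\flat(\zeta)(w-w_+)(w-w_-),\qquad\chi=-B^\flat(\zeta)-wA^\flat(\zeta).
\]
So $\rho=(w-w_+)/(w-w_-)$ is defined and nonzero, and $\rho'/\rho=w_--w_+$ has degree $1/2$. No nonzero multiple of this is a logarithmic derivative of an element algebraic over $\kk(X^\flat)$. Hence $\rho$ is transcendental and brings no new constants, which completes the induction. The required valuations are $\rho=0$ and $\rho=\infty$.
\end{proof}

\section{Invariant subvarieties}

\begin{prop}\label{simple}
Let $\fp\subset\cR$ be a homogeneous differential prime ideal with $\fp\cap\C[P,k]=0$. Then $\fp=0$.
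\end{prop}

We first deduce Theorem \ref{T2}, in the form needed later.

\begin{proof}[Proof of Theorem \ref{T2}]
Choose $\ep_0$ so that $\ep_0,\dots,\ep_l$ are algebraically independent over $\Q$. Suppose that \eqref{lax}, with this $P$ and $k=1$, has a solution $(X,T)$ of transcendence degree less than $2n$ over $\C(x)$. Specializing the constants that define its locus, we get such a solution over $\overline{\Q(\ep)}(x)$. This solution has transcendence degree at most $N+2n=\dim\cR-2$ over $\Q$. So the homogeneous polynomials over $\overline\Q$ that vanish on it generate a nonzero differential prime of $\cR$. This prime meets $\C[P,k]$ trivially, contrary to Proposition \ref{simple}.
\end{proof}

\medskip\noindent{\bf Averaging.}
Let $\mathcal V$ be the zero set of $\fp$. We have $\hbar\notin\fp$, and $\mathcal V_0=\mathcal V\cap\{\hbar=0\}$ is nonempty because $\mathcal V$ is a cone. Call $\kappa$ and the coefficients of $\Delta$ and $T$ the \emph{slow variables}. Their derivatives lie in $\hbar\cR$. Let $t_1,\dots,t_b$ be a family of slow variables, algebraically independent on some component of $\mathcal V_0$, with $b$ as large as possible. Put
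\[
\kk=\overline{\C(t_1,\dots,t_b)},\qquad\fo=\kk[\varpi]_{(\varpi)},\qquad\varpi^d=\hbar.
\]
For sufficiently divisible $d$, the normalization of $(\cR/\fp)\otimes_{\C[t,\hbar]}\fo$ has reduced special fibre, by Abhyankar's lemma. Let $\cA$ be its Zariski localization along one connected component of that fibre. A bar denotes reduction modulo $\varpi$.

In characteristic zero derivations extend to the normalization \cite{S}, so $\cA$ is a differential domain. We have $\varpi'\in\hbar\varpi\cA$, and
\begin{equation}\label{slow}
\phi'\in\hbar\cA,\qquad\overline{\phi'/\hbar}=\sum_j\frac{\partial\bar\phi}{\partial t_j}\,\overline{t_j'/\hbar}\qquad(\phi\in\fo).
\end{equation}
By the maximality of $b$, the slow variables reduce to elements of $\kk$. So $\bar X$ is stationary on each component, and $\bar\cA$ is finite over $\kk[\bar X]$. By Lemma \ref{bounded}(1) and connectedness, the constants of $\bar\cA$ are exactly $\kk$. Consequently
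\begin{equation}\label{lift}
c\in\cA,\quad c'\in\hbar\cA\qquad\Longrightarrow\qquad c\in\fo+\hbar\cA.
\end{equation}
Indeed, if $c=\phi+\varpi^rc_1$ with $\phi\in\fo$ and $r<d$, then $\bar c_1$ is a constant, and $r$ can be increased.

Write $\bar\Delta=S^2Q$, and define $\gamma$ and $a$ as in Section 3.

\begin{lem}\label{count}
One has $a=\gamma$ and $b=N+\gamma+1$. The nonleading coefficients of $S$ and $Q$, together with $\bar T_0,\dots,\bar T_n$ and, if $e=1$, with $\bar\kappa$, are algebraically independent over $\C$.
\end{lem}

\begin{proof}
Define a $\kk$-linear map
\[
\mu:\Omega_{\kk/\C}\to\bar\cA/\bar\cA\,',\qquad dt_j\mapsto\big[\,\overline{t_j'/\hbar}\,\big].
\]
By \eqref{slow} and \eqref{lift}, $\mu(d\bar c)=[\,\overline{c'/\hbar}\,]$ whenever $c'\in\hbar\cA$.

We first show $\dim\ker\mu\ge N$. A nonzero element of $\C[P,k]$ can be written as $\varpi^rc_1$ with $\bar c_1\neq0$. Then $\bar c_1$ is a constant, so $c_1$ is a unit. Hence the $\varpi$-adic valuation ring of $\C(P,k)$ lies in $\cA$. Its residue field lies in $\kk$, and the differentials of its elements lie in $\ker\mu$. The valuation of a component of the special fibre is divisorial over $\C$, and $\trdeg\C(P,k)=N+1$. By Abhyankar's inequality this residue field has transcendence degree $N$.

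Next we show $\operatorname{rank}\mu\ge a+1$. Let $\mathcal N$ be the span of the classes of the coefficients of $\bar A$. It has dimension at least $a+1$ by Lemma \ref{bounded}(2). If $\bar\kappa\ne0$, the image of $\mu$ contains $\mathcal N$ by \eqref{lax}. If $\bar\kappa=0$, then $e=1$, and by \eqref{delta} the image contains the classes of the coefficients of $\bar T\bar A-2\bar\Delta$. If these did not span $\mathcal N$, a nonzero functional $\ell$ on $\mathcal N$ would satisfy $\bar T\,\ell(\bar A)=2\ell(1)\bar\Delta$. Then $\bar T$ would divide $\bar\Delta$, giving $b\le2n+1<N$. This contradicts the first step.

Counting the coefficients of $\bar T$, $\bar\kappa$ and $S$, we obtain
\[
N+a+1\le b\le N-\gamma+\trdeg\C(Q).
\]
If $a<\gamma$, the left side is at least $N+2$, while the right side is at most $N+1$ by Lemma \ref{codim}. So $a=\gamma$, and equality holds throughout.
\end{proof}

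\begin{lem}\label{melnikov}
One has $\bar X(\zeta)=0$ in $\bar\cA$ for every root $\zeta$ of $S$.
\end{lem}

\begin{proof}
Put $\br{Y,Z}=\frac12\operatorname{tr}YZ$, so that $\Delta=\br{X,X}$. By \eqref{lift} and Newton's method, $\zeta$ lifts to $\hat\zeta\in\fo$ with $\Delta_\lambda(\hat\zeta)\in\hbar\cA$. Let $Y=X(\hat\zeta)$, $Y_1=X_\lambda(\hat\zeta)$ and $\nabla=d/dx-\operatorname{ad}U_v(\hat\zeta)$. Modulo $\hbar$ we have
\begin{equation}\label{YY}
\br{Y,Y_1}\equiv0,\qquad\nabla Y\equiv0,\qquad\nabla Y_1\equiv[E_{21},Y].
\end{equation}
Write $\br{Y,Y}=\phi+\hbar G$ with $\phi\in\varpi\fo$ and $G\in\cA$. By \eqref{delta}, the function $\Gamma=-2\bar G/\bar T(\zeta)$ satisfies $\Gamma'=-\bar A(\zeta)$.

The zero set $Z_0$ of $\bar Y$ in $\operatorname{Spec}\bar\cA$ is invariant. By Lemma \ref{bounded}(1), $\Gamma$ takes finitely many values on it. Suppose that $\bar Y\ne0$ on a component $Z$. By Lemmas \ref{bounded}(1) and \ref{node}(2), $\Gamma=c_Z+\chi$ on $Z$ with $c_Z\in\kk$, and both $c_Z+\chi_0$ and $c_Z-\chi_0$ are values of $\Gamma$ on $Z_0$. It therefore suffices to prove that $\Gamma$ is constant on $Z_0$.

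Order the $\Q$-vector space $\kk$ so that $\chi_0>0$. Let $p$ be a closed point of $Z_0$ where $\Gamma$ is largest. We work in the henselization of $\cA$ at $p$, with maximal ideal $\mathfrak m$. There $\br{Y_1,Y_1}$ has a square root $\chi_1$ with value $\chi_0$. Decompose $Y=Y^++Y^0+Y^-$ according to the eigenvalues $2\chi_1,0,-2\chi_1$ of $\operatorname{ad}Y_1$. By \eqref{YY}, $\hbar$ divides $Y^0$. Hence
\begin{equation}\label{link}
\phi+\hbar G\equiv2\br{Y^+,Y^-}\pmod{\hbar^2}.
\end{equation}
On a branch through $p$ with $\bar Y^-\ne0$ we would have $\chi=-\chi_1$. Then $\Gamma(p)=c_Z-\chi_0$ would not be largest. So $\bar Y^-=0$.

We claim that $\hbar$ divides $Y^-$. If not, write $Y^-=\varpi^rY^*$ with $0<r<d$ and $\bar Y^*\ne0$. By \eqref{link}, $\phi\in\varpi^r\mathfrak m$. Thus $\phi\in\varpi^{r+1}\fo$, and $\br{\bar Y^+,\bar Y^*}=0$. On a branch where $\bar Y^*\ne0$ we get $\bar Y^+=0$, and so $\bar Y=0$.

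The two eigenlines are isotropic, so $\nabla$ has no component from one to the other. Thus $\nabla Y\equiv0$ shows that $\overline{\nabla Y^*}$ has no component in either eigenline. Moreover $\br{\nabla Y^*,Y_1}=-\br{Y^*,\nabla Y_1}$ vanishes on this branch by \eqref{YY}. So $\bar Y^*$ is a nonzero horizontal nilpotent matrix there. This contradicts Lemma \ref{node}(1) and proves the claim.

Now \eqref{link} gives $\phi+\hbar G\in\hbar\mathfrak m$. Hence $\phi\in\hbar\fo$ and $\bar G(p)=-\overline{\phi/\hbar}$. Reversing the order and the sign of $\chi_0$, we find the same value where $\Gamma$ is smallest. So $\Gamma$ is constant on $Z_0$.
\end{proof}

Lemmas \ref{count} and \ref{melnikov} show that $\mathcal V_0$ contains the set
\[
\Sigma_\gamma=\{\hbar=0,\ X=S\tilde X\},
\]
where $S$, $\tilde X$, $T$ and (for $e=1$) $\kappa$ are arbitrary with $\deg S=n-\gamma$. They also show that
\begin{equation}\label{dimV}
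\dim\Sigma_\gamma=N+2\gamma+1,\qquad\dim\mathcal V=N+2\gamma+2.
\end{equation}

\medskip\noindent{\bf The formal solution.}
We now use the ``$0$-parameter solution'' of exact WKB analysis (cf.\ \cite{T}). Consider the space with coordinates $(w^0_0,\dots,w^0_l,v)$. Let $\cO_*$ be the ring of the open set on which the $w_j^0$, their sum, and the sum of their reciprocals are all nonzero. The functions
\[
\ep_j=(w_j^0)^2-v\quad(0\le j\le l),\qquad\xi=2\sum_jw_j^0
\]
are \'etale coordinates on it. Give $\cO_*[[k]]$ the derivation $k\,\partial/\partial\xi$.

The chain \eqref{chain}, with $kx=\xi$, has a unique solution $w_j\equiv w_j^0\pmod k$ in this ring. Indeed, one equation follows from the others, and at each order one solves a linear system prescribing the differences $w^0_{j+1}\delta_{j+1}-w^0_j\delta_j$ and the sum $\sum\delta_j$. This solution defines a differential homomorphism $\iota:\cR\to\cO_*[[k]]$.

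\begin{lem}\label{dense}
The homomorphism $\iota$ is injective.
\end{lem}

\begin{proof}
For $0\le i<n$ invert $w^0_{2i+1}-w^0_{2i}$. Then $\phi_i=f_{2i}/\alpha_{2i}$ is the unique solution of
\[
\phi_i'=(w_{2i+1}-w_{2i})\phi_i+1,
\]
and it is a unit. It suffices to show that the $2n$ elements $w_{2i}$ and $w_{2i}-1/\phi_i$ are algebraically independent over $\C(\ep,k,\xi)$.

Suppose there is a polynomial relation. Restrict it successively to the hypersurfaces $w^0_{2i+1}=-w^0_{2i}$, each time first dividing by the largest possible power of $\alpha_{2i}$. We obtain a nontrivial relation on the locus where all $f_{2i}=0$ and $\ep_{2i}=\ep_{2i+1}=:c_i$. On this locus $u_0=u_2=\dots=u_{2n}=:u$, and the remaining equations give
\[
u=\frac{\xi^2}4+\beta\quad(e=0),\qquad u=\frac{\xi^2}{16}+\beta+\frac{\alpha_{2n}^2-k^2/4}{\xi^2}\quad(e=1).
\]
Here $\beta$ is a constant not involving the $c_i$. The elements $w_{2i}$ and $w_{2i}-1/\phi_i$ are now two distinct solutions of $w^2-w'=u+c_i$.

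The equations $\psi''=(u+c_i)\psi$ are Weber or Whittaker equations with algebraically independent parameters, so each has Galois group $SL_2$ \cite{DL}. Their adjoint equations are pairwise nonisomorphic, because their formal exponents at infinity involve different $c_i$. By the Goursat--Kolchin--Ribet criterion \cite[1.8.2]{K}, their direct sum has group $SL_2^n$. This group acts transitively on $n$-tuples of pairs of distinct lines. So the $2n$ Riccati solutions are algebraically independent, a contradiction.
\end{proof}

\begin{proof}[Proof of Proposition \ref{simple}]
At $k=0$ the formal solution has $M=\prod_j(w_j^0+U_v)$. Thus $\iota$ induces a map $\operatorname{Spec}\cO_*\to\Sigma_0$. It has finite fibres, so it is dominant. Let $q$ be the image of a very general point. At $q$ we have $X=\prod_{j=1}^n(\lambda-\zeta_j)U_v$, and the numbers $\nu_j=2\sqrt{v+\zeta_j}$ are linearly independent over $\Q$.

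The vector field \eqref{lax} vanishes at $q$. Its linear part acts on $\delta X(\zeta_j)$ modulo $U_v(\zeta_j)$ by $\operatorname{ad}U_v(\zeta_j)$. So it has the eigenvalues $\pm\nu_j$, and the eigenvalue $0$ with multiplicity $N+2$.

Let $\hat\cO$ be the completion of $\cR$ at $q$. The semisimple part of the derivation is diagonal in suitable formal coordinates, among which are $y_j^\pm$ of weights $\pm\nu_j$. It preserves every differential ideal and commutes with every differential local homomorphism. In particular the differential ideals are stable under the corresponding torus $\mathbb G_m^n$. Let $\mathbb T$ be the product of its factors with $j>\gamma$.

Take the smooth branch of $\Sigma_\gamma$ at $q$ along which $S$ is close to $\prod_{j>\gamma}(\lambda-\zeta_j)$. It is invariant, and $\mathbb T$ acts trivially on it. Let $\mathfrak q$ be a minimal prime of $\fp\hat\cO$ that vanishes on this branch. It is a differential ideal, and $\hbar\notin\mathfrak q$. The domain $(\hat\cO/\mathfrak q)^{\mathbb T}$ maps onto the ring of the branch, and $\hbar$ lies in the kernel. By \eqref{dimV} its dimension is at least that of $\hat\cO/\mathfrak q$.

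A nonzero element of nonzero weight is transcendental over the invariants. Apply the dimension formula to the algebra generated over the invariants by the $y_j^\pm$ with $j>\gamma$, whose completion is $\hat\cO/\mathfrak q$. It follows that all these $y_j^\pm$ lie in $\mathfrak q$. By \eqref{dimV} they generate $\mathfrak q$.

On the completion of $\cO_*[[k]]$ at the chosen point, the derivation $k\,\partial/\partial\xi$ has semisimple part zero. So $\iota$ kills every $y_j^\pm$, and hence it kills $\fp$. By Lemma \ref{dense}, $\fp=0$.
\end{proof}

\section{Irreducibility}

In this section $\alpha$ is arbitrary and $K_0=\overline{\C(x)}$. Let $K_m$ be the field generated over $K_0$ by $m$ independent general solutions of one system. Extend the total degree in $x$ and the $f_j$ to a valuation $\deg$ of $\overline{K_m}$. Let $\lc(c)$ be the residue of $cx^{-\deg c}$, with $\lc(0)=0$. Since $\deg c'\le\deg c+1$, the operator $x^{-1}d/dx$ induces a derivation $\partial$ of the residue field.

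Divide each coefficient of $X$, $T$, $\kappa$ by the power of $x$ given by its weight, and denote the residues by a bar. For each of the $m$ solutions, $\bar X$ is stationary and
\[
\bar\kappa^2\bar\Delta=\tfrac14\bar T^2-(-\lambda)^N,\qquad\bar\kappa,\ \bar T_0\in\C^*.
\]
The residues of the $f_j/x$ are nonzero. So no partial product of $\bar M=\prod\Lambda(\bar w_j,0)$ vanishes at $\lambda=0$, and $\bar M$ determines $\bar w$ rationally. Stationary matrices with a given $\Delta$ depend on at most $n$ parameters. Hence $\bar T_1,\dots,\bar T_n$ are algebraically independent.

\begin{lem}\label{jac}
The curve $y^2=\bar\Delta$ is smooth, it has $n$ moduli, and its Jacobian $J$ is simple.
\end{lem}

\begin{proof}
Specialize to $M=(c+U_{c^2})^N$ with $c=1/2N$. This curve has $n$ nodes $\zeta_j=\nu_j^2-c^2$, where $\nu_j=\sqrt{-1}\,c\tan(\pi j/N)$, and $T(\zeta_j)\ne0$. Since $\delta\Delta=T\,\delta T/2\kappa^2$ with $\delta T$ arbitrary of degree less than $n$, the family smooths the nodes independently. This proves the first two assertions.

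Suppose that the rational Hodge structure splits orthogonally into two nonzero parts. Powers of the $n$ Picard--Lefschetz transformations preserve the splitting, so each vanishing cycle lies in one part. Both parts occur, since these cycles span a Lagrangian subspace. Take them as $a$-cycles. If the $i$-th and the $j$-th lie in different parts, the period $\tau_{ij}$ is rational. But $e^{2\pi\sqrt{-1}\tau_{ij}}$ tends to the cross ratio $(\nu_i-\nu_j)^2/(\nu_i+\nu_j)^2$, which lies strictly between $0$ and $1$.
\end{proof}

The $m$ Jacobians have independent moduli, so they are pairwise nonisogenous. Thus $\partial$ is tangent to no proper abelian subvariety of their product. The constants of the residue field therefore form the algebraic closure $\kk$ of the field generated by all the $\bar T_j$. By Lemma \ref{theta}, the element $1$ and the $mn$ elements $\bar A_j$ are linearly independent over $\kk$ modulo derivatives.

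\begin{lem}\label{whitham}
Let $c\in\overline{K_m}$ have degree $0$. If $\lc(c)$ and $\lc(c')$ are constants, then $\lc(c)\in\C$ and $\deg c'<-1$.
\end{lem}

\begin{proof}
Let $t_j=T_j/x^{2j+1+e}$, for $1\le j\le n$ and for all $m$ solutions. By \eqref{lax}, $xt_j'$ has residue $\bar\kappa\bar A_j-(2j+1+e)\bar T_j$.

Work in the completion of a finitely generated field containing $c$, with a root of $1/x$ as uniformizer. Every residual constant lifts to an element $\phi$ algebraic over $\C(t)$, and $\deg\phi'\le-1$. Subtracting terms $\phi_rx^{-r}$ successively, we get
\[
c=\sum_{0\le r<r_0}\phi_rx^{-r}+x^{-r_0}G,\qquad\deg G\le0,
\]
where either $r_0=2$, or $r_0<2$ and $\partial\bar G\ne0$. In the second case $\lc(c')=\partial\bar G$ would be a nonzero constant and a derivative, which is impossible. So $r_0=2$, and the residue of $xc'$ is
\[
\sum_j\frac{\partial\bar\phi_0}{\partial\bar T_j}\big(\bar\kappa\bar A_j-(2j+1+e)\bar T_j\big)+\partial\bar G.
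\]
By hypothesis it is a constant. The linear independence above gives first $\bar\phi_0\in\C$, and then that this constant is zero.
\end{proof}

\begin{prop}\label{subfield}
$(1)$ The constants of $K_m$ are $\C$.

$(2)$ Let $E$ be a differential field with $K_0\subsetneq E\subset\overline{K_1}$. Then some element of $E$ has a nonconstant leading coefficient, and $\trdeg_{K_0}E=2n$.
\end{prop}

\begin{proof}
(1) Let $c\ne0$ be a constant of degree $r$. Lemma \ref{whitham}, applied to $cx^{-r}$, gives $r=0$ and $\lc(c)\in\C$. Then $c-\lc(c)$ is a constant of negative degree, so it is zero.

(2) By Abhyankar's inequality, the residue field $\bar E$ satisfies $\trdeg_\C\bar E=\trdeg_{K_0}E>0$. By Lemma \ref{whitham} it does not consist of constants.

We may now assume that $E$ is algebraically closed. Let $\kk_1$ be the constants of $\bar E$. The fields $\bar E$ and $\kk$ are linearly disjoint over $\kk_1$. The derivations of $\overline{\kk(J)}$ over $\bar E\kk$ form a $\partial$-stable space, which is therefore spanned by constant vector fields. Since $J$ is simple, a nonzero constant vector field kills only $\kk$. So this space is zero, and $\trdeg_{\kk_1}\bar E=n$.

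The sum of the conjugates over $\bar E\kk$ of the generic point of $J$ is a nonconstant point of $J(\bar E\kk)$, because its logarithmic derivative is a positive multiple of $\partial$. Hence $J$ is a quotient of the Albanese variety of a variety defined over $\kk_1$. By Chow's rigidity theorem and Torelli's theorem, the curve is defined over $\kk_1$. Lemma \ref{jac} gives $\trdeg_\C\kk_1=n$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T1}]
We use the model theory of differentially closed fields; see \cite{P} for the terminology. Let $p$ be the type over $K_0$ of a general solution $f$. The theorem says that $p$ is minimal. By Proposition \ref{subfield}(2), $p$ admits no proper fibrations. By \cite[Proposition 2.3]{MP}, one of the following holds.
\begin{enumerate}
\item[(i)] $p$ is almost internal to a minimal type that is not locally modular.
\item[(ii)] $f$ is interalgebraic over $K_0$ with finitely many independent realizations of a minimal type over $K_0$.
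\end{enumerate}
In case (i), $p$ is nonorthogonal to the constants \cite{HS}. Then some $K_m$ has a new constant, contrary to Proposition \ref{subfield}(1). In case (ii), Proposition \ref{subfield}(2) shows that there is only one realization.
\end{proof}

\section{Algebraic relations}

From now on all parameters are generic. In particular no $\alpha_j$ vanishes on their $\widetilde W$-orbits.

\begin{lem}\label{apriori}
Let $w$ be a solution in a field with a valuation $\deg$, trivial on $\C$, such that $\deg c'\le\deg c+1$ and $|\deg x|\le1$. Then $\deg w_j\le1$ for all $j$.
\end{lem}

\begin{proof}
Suppose $r=\max\deg w_j>1$. By \eqref{chain} the leading terms of the $w_j$ agree up to sign. If those of $w_j$ and $w_{j+1}$ are opposite, then $f_j'=f_j(w_{j+1}-w_j)+\alpha_j$ gives $\deg f_j\le-r$. Delete this pair. The shorter cycle still satisfies the differential equations in \eqref{chain}, with the $\alpha_j$ replaced by elements of degree at most $0$, so we can repeat. At the end either nothing remains, or all the remaining signs agree. So $x=2\sum w_j$ has degree at most $-r$ or equal to $r$. Both are excluded.
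\end{proof}

Next we remove poles by reflections, in the spirit of \cite{NTY}.

\begin{lem}\label{poles}
Let $f$ be a solution in Puiseux series in $z=x-x_0$, where $x_0\neq0$, over any field of constants. Then finitely many reflections turn $f$ into a power series solution, each $s_j$ being applied to a solution whose $f_j$ vanishes at $z=0$. In particular $f$ is a Laurent series.
\end{lem}

\begin{proof}
By Lemma \ref{apriori}, $w_j=r_j/z+o(1/z)$. The chain gives $r_{j+1}=-r_j$ or $r_{j+1}=r_j-1$. Only $\Q$-linear relations will be used, so we may treat the $r_j$ as real numbers. Since $\alpha_j\ne0$, the order of $f_j$ is at most $1$. If it is less than $1$, it equals $r_{j+1}-r_j$.

If $r_j$ is the smallest residue, then $r_{j+1}=-r_j$. If moreover $r_j<-1/2$, then $f_j\sim\alpha_jz/(1+2r_j)$. By \eqref{sw}, $s_j$ replaces $(r_j,r_{j+1})$ by $(-r_j-1,r_j+1)$. This lowers $\sum|r_i|$, and the residues stay in a discrete set. So we may assume that all $r_i\ge-1/2$.

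The largest residue is the negative of its predecessor. Hence all $|r_i|\le1/2$, and $r_{i+1}=-r_i$ for every $i$. If the residues are nonzero, then $N$ is even and the $f_j$ with $r_j<0$ vanish at $z=0$. But their sum is $x/2$. So all $r_i=0$, and no $f_j$ has negative order. A bounded Puiseux solution of a regular system is a power series.
\end{proof}

Call a divisorial valuation of a differential function field \emph{transversal} if the derivation preserves its ring but not its maximal ideal. The completion is then a Laurent series field in $z=x-x_0$ over its constants, with $'=d/dz$. For valuations trivial on $\C(x)$ we have $x_0\neq0$.

\begin{prop}\label{etale}
Let $F\supset\C(x)$ be an algebraically closed differential field, and let $f$ be general over $F$. If a solution $\tilde f$ of any of the systems is algebraic over $F(f)$, then $\tilde f\in F(f)$.
\end{prop}

\begin{proof}
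By Theorems \ref{T1} and \ref{T2}, no prime divisor of $\operatorname{Spec}F[f]=\mathbb A^{2n}_F$ is invariant. So all of them are transversal, and by Lemma \ref{poles} the extension $F(f,\tilde f)/F(f)$ is unramified along them. Purity of the branch locus and the simple connectedness of affine space give the result.
\end{proof}

Let $K=K_0(f)$, and let $\mathcal D$ be the set of its transversal valuations over $K_0$. This set depends only on the differential field $K$. Let $\Theta_{j+1}\in\mathcal D$ be the divisor $f_j=0$ in the affine space $\operatorname{Spec}K_0[s_j(f)]$. By \eqref{sw}, along $\Theta_j$ we have
\begin{equation}\label{upole}
u_j=2z^{-2}+O(1),\qquad u_i=O(1)\quad(i\not\equiv j).
\end{equation}

\begin{lem}\label{divisors}
$(1)$ The set $\mathcal D$ consists of the prime divisors of $\operatorname{Spec}K_0[f]$ and of $\Theta_0,\dots,\Theta_l$.

$(2)$ An element of $K$ that is regular at every member of $\mathcal D$ lies in $K_0$.
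\end{lem}

\begin{proof}
(1) Suppose that $f$ is regular at $Z\in\mathcal D$. Its series is determined by its initial value, so this value generates the residue field over $K_0$. Hence the centre of $Z$ is a divisor.

If $f$ is not regular at $Z$, apply Lemma \ref{poles}, and let $s_j$ be the last reflection used. It produces a regular solution $\hat f$, and $Z$ is the divisor $\hat f_j=0$. For $i\ne j$, the $i$-th component of $s_j(\hat f)$ does not vanish at $Z$: it either has a pole or equals $\hat f_i$. A preceding reflection could therefore only be $s_j$, applied to the regular solution $\hat f$, which does not occur. So $f=s_j(\hat f)$ and $Z=\Theta_{j+1}$.

(2) These elements form a differential ring $\cO$. The proof of Theorem \ref{T2} shows that $K_0[X,T]$ has no nontrivial differential ideals. So it is regular, all its prime divisors lie in $\mathcal D$, and $\cO\subset K_0[X,T]$.

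Use the notation of Section 5. The rescaled coefficients of $X$ generate a smooth algebra over the valuation ring of $K_0(T)$, with special fibre $J\setminus\Theta$. Thus the leading coefficients of elements of $\cO$ are regular on $J\setminus\Theta$.

The same holds for the rotated solution $\pi(f)$, with another theta divisor on $J$. The two divisors differ. Indeed
\[
\bar w_0=\frac{\bar T(0)/2+\bar\kappa\bar B(0)}{\bar\kappa\bar A(0)}
\]
has a pole on $J\setminus\Theta$, and hence so has $\bar u_1=\bar u_0+2\partial\bar w_0$. The leading coefficients are therefore regular outside a set of codimension two, so they are constant. By Proposition \ref{subfield}(2), $\cO=K_0$.
\end{proof}

We also need the Puiseux solutions at $x=\infty$. By Lemma \ref{apriori} and \eqref{chain}, such a solution satisfies
\[
w_j\sim\frac{\sigma_jx}{2|\sigma|},\qquad\sigma\in\{\pm1\}^N,\quad|\sigma|:=\sum_j\sigma_j>0.
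\]
For each $\sigma$ there is exactly one solution, since at each order one solves a linear system prescribing the differences $\sigma_{j+1}\delta_{j+1}-\sigma_j\delta_j$ and the sum $\sum\delta_j$. It is an odd Laurent series in $1/x$. The first two orders give, for $0\le j\le l$,
\begin{equation}\label{uinf}
u_j=\frac{x^2}{4|\sigma|^2}-\frac12-\frac1{|\sigma|}\Big(\sum_{i=0}^l\sigma_i\ep_i-\sum_{i<j}\sigma_i\Big)+O(x^{-2}).
\end{equation}

\begin{prop}\label{pair}
If two solutions $f,\tilde f$ are algebraically dependent over $K_0$, then they have the same type, and $(\tilde\alpha,\tilde f)=\omega(\alpha,f)$ for some $\omega\in\widetilde W$.
\end{prop}

\begin{proof}
By Theorems \ref{T1} and \ref{T2} and Proposition \ref{etale}, $K_0(f)=K_0(\tilde f)=K$. Since $K_0[f]$ is factorial, Lemma \ref{divisors}(1) gives $\phi\in K^*$ and integers $m_j$ such that $\phi$ has divisor $\tilde\Theta_0-\sum m_j\Theta_j$ on $\mathcal D$. By \eqref{upole} and Lemma \ref{divisors}(2),
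\begin{equation}\label{normal}
\tilde u_0=\sum_{j=0}^lm_ju_j-2(\log\phi)''+\psi,\qquad\psi\in K_0.
\end{equation}

Fix an embedding of $K_0$ in the field of Puiseux series at infinity. By Theorem \ref{T2}, its differential extensions to $K$ correspond to the sign vectors $\sigma$, and equally to the sign vectors $\tilde\sigma$. We obtain a bijection $\sigma\mapsto\tilde\sigma$. Under each embedding $(\log\phi)''=O(x^{-2})$, while $\psi$ does not depend on $\sigma$.

Compare the terms in $x^2$ in \eqref{normal}, using \eqref{uinf}:
\[
|\tilde\sigma|^{-2}=\Big(\sum m_j\Big)|\sigma|^{-2}+\text{const}.
\]
Since $|\tilde\sigma|$ is not constant, $\sum m_j\ne0$. So the bijection carries the level sets of $|\sigma|$ onto those of $|\tilde\sigma|$. For $|\sigma|=N,N-2,\dots$ these sets have the strictly increasing cardinalities $1,N,\dots$. Hence $\tilde N=N$, $|\tilde\sigma|=|\sigma|$ and $\sum m_j=1$.

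In particular, the vector whose only minus sign is at $i$ goes to the vector whose only minus sign is at $\tau(i)$, for some permutation $\tau$. The constant terms of \eqref{normal} now give
\begin{equation}\label{param}
\tilde\ep_{\tau(i)}=\ep_i-\sum_{j>i}m_j+\text{const}\qquad(0\le i\le l).
\end{equation}
So $\tilde\alpha\in\widetilde W\alpha$. Replace $f$ by a transform under $\widetilde W$ such that $\tilde\ep=\ep$, and repeat the argument. Since $\alpha$ is generic, \eqref{param} now forces $\tau=1$. Then $f$ and $\tilde f$ have the same image under an embedding of $K$, so they are equal.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T3}]
The solutions of each system realize a single minimal type over $K_0$, and this type is orthogonal to the constants. By the trichotomy of Hrushovski and Sokolovi\'c (\cite{HS}; see also \cite{NP2}), it is either geometrically trivial or nonorthogonal to the Manin kernel $\mathbf A^\sharp$ of a simple abelian variety $\mathbf A$. We exclude the second case by the argument of \cite{Na}.

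In that case, over some algebraically closed differential field $F$, a general solution $f$ is interalgebraic with a generic point $y\in\mathbf A^\sharp$. Choose $y_r\in\mathbf A^\sharp$ with $ry_r=y$, and choose $f_r$ such that $(y_r,f_r)$ is conjugate to $(y,f)$ over $F$. By Proposition \ref{etale}, $f_r\in F(f)$. So the degree of $F\br{y_r,f}$ over $F(f)$ is bounded independently of $r$, and hence so is its degree over $F\br y$. But $\mathbf A^\sharp$ contains all the torsion points, so $y_r$ has $r^{2\dim\mathbf A}$ conjugates over $F\br y$. This is a contradiction.

All the types are therefore trivial. Nonorthogonal trivial minimal types over $K_0$ have realizations that are interalgebraic over $K_0$ \cite[Corollary 2.5.5]{P}. So a dependent family of solutions contains a dependent pair, and Proposition \ref{pair} applies.
\end{proof}

\appendix
\section{Appendix}

\subsection*{Passage to the dressing chain}
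For $l=2n$, the equations $f_j=w_j+w_{j+1}$ determine $w$. They give
\[
w_1-w_0=f_1-f_2+\dots-f_{2n},
\]
so \eqref{even} is \eqref{chain} with $d/dt=d/dx$.

For $l=2n+1$ and $g_0=g_1\neq0$, they determine $w_j$ up to adding $(-1)^jc$. We fix $c$ by the condition
\[
\sum_{r=0}^n\big(f_{2r}(w_{2r+1}-w_{2r})+\alpha_{2r}\big)=\frac k2,
\]
which is equivalent to the same condition for odd indices. Solving it gives
\[
g_0(w_1-w_0)=\sum_{1\le r\le s\le n}(f_{2r-1}f_{2s}-f_{2r}f_{2s+1})+\frac k2-\sum_{r=0}^n\alpha_{2r}.
\]
Hence $g_0\big(f_0(w_1-w_0)+\alpha_0\big)$ is the right side of \eqref{odd} for $j=0$. By rotation, \eqref{odd} is \eqref{chain} with $d/dt=g_0\,d/dx$ and $g_0=kx/2$.

\end{document}
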